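\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}_2}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\lsim}{\preccurlyeq}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\renewcommand{\d}{\,\mathrm d}
\renewcommand{\pmod}[1]{\,\,(\mathrm{mod}\,{#1})}

\title{Divisor correlations in arithmetic progressions beyond the spectral barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an asymptotic formula with a power saving for the sum of $d(n)d(n+h)$ over $n\asymp X$ in a single arithmetic progression of modulus $q>X^{1/3}$. The known spectral estimates stop at $X^{1/3}$ even under the Selberg and Ramanujan--Petersson conjectures. Our result is unconditional, is uniform in the shift and in the residue class, and holds for all square-free $q\le X^{1/3+\eta}$ with a suitable small factor. The proof uses this factor to break the sum into bilinear forms of small dimension, whose matrices behave like random ones.
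\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Since the work of Deshouillers and Iwaniec \cite{DI} and Motohashi \cite{Mot}, the spectral theory of automorphic forms has been the main tool for studying the correlation $d(n)d(n+h)$. When a congruence condition is imposed on $n$, the number of forms in the spectral expansion grows with the modulus. Their contributions are added in absolute value, and this limits the size of the modulus however small each contribution is assumed to be.

The basic example is the sum
\begin{align}\label{eq:basic}
\sum_{\substack{X<n\le 2X\\ n\equiv r\pmod q}}d(n)d(n+h).
\end{align}
For square-free $q$ coprime to $h$, Grimmelt and Merikoski \cite[Corollary 1.3]{GM1} evaluated a smoothed version of \eqref{eq:basic} with the error term
\begin{align}\label{eq:GM}
O\Big(X^{1/2+\eps}q^{1/2}\big(|h|^\theta+(X/q)^\theta\big)\Big),\qquad \theta=7/64 .
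\end{align}
This is non-trivial up to about $q=X^{0.28}$ for small $h$, and up to about $q=X^{0.26}$ for $|h|\asymp X$. The Selberg and Ramanujan--Petersson conjectures would allow $\theta=0$ and give the range $q\le X^{1/3-\eps}$. The factor $q^{1/2}$ that remains comes from the number of harmonics. In this paper we pass the exponent $1/3$ without assuming any conjecture.

The expected main term for \eqref{eq:basic}, when $\gcd(r(r+h),q)=1$, is
\begin{align}\label{eq:MT}
\mathrm{MT}(X,q,h):=\frac{\varphi(q)^2}{q^3}\sum_{\substack{c\ge1\\ \gcd(c,q)=1}}\frac{\mathfrak r_c(h)}{c^2}\int_X^{2X}L_c(x)L_c(x+h)\d x .
\end{align}
Here $\mathfrak r_c(h)$ is the Ramanujan sum and, with Euler's constant $\gamma$,
\begin{align*}
L_c(x):=\log\frac{x}{c^2}+2\gamma+2\sum_{p|q}\frac{\log p}{p-1}.
\end{align*}
The main term has size $X^{1+o(1)}/q$. Our argument treats cusp forms at the same time.

\begin{definition}[Discrepancy]
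Let each of $\lambda_1,\lambda_2$ be either the divisor function or the sequence of normalised Hecke eigenvalues of a fixed holomorphic cusp form for $\SL(\Z)$. We define
\begin{align*}
E(X;q):=\max_{1\le|h|\le X/2}\ \max_{\gcd(r(r+h),q)=1}\bigg|\sum_{\substack{X<n\le 2X\\ n\equiv r\pmod q}}\lambda_1(n)\lambda_2(n+h)-\1_{\lambda_1=\lambda_2=d}\,\mathrm{MT}(X,q,h)\bigg| .
\end{align*}
\end{definition}

\begin{theorem}\label{thm:main}
Let $0<\eta\le\eta_0:=1/200000$. Let $q$ be square-free and suppose that either
\begin{enumerate}
\item[(i)] $q\le X^{1/3-20\eta}$, or
\item[(ii)] $q\le X^{1/3+\eta}$ and $q$ has a divisor in $[X^{200\eta},X^{1/600}]$.
\end{enumerate}
Then for any $\eps>0$ we have
\begin{align*}
E(X;q)\ll_{\eps,\eta,\lambda_1,\lambda_2}\frac{X^{1-\eta+\eps}}{q}.
\end{align*}
\end{theorem}

Part (i) gives, for every square-free modulus and all $1\le |h|\le X/2$, the range that follows from \eqref{eq:GM} only with $\theta=0$. Part (ii) is the main result. It involves no averaging over $q$, $r$ or $h$, and nothing is assumed about the complementary divisor, which may be prime.

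\subsection{Applications}
Most integers have a divisor as in (ii). Hence the barrier is passed for all but a small proportion of the moduli.

\begin{corollary}[Almost all moduli]\label{cor:almostall}
Let $0<\eta\le\eta_0$, let $X$ be large in terms of $\eta$, and let $D\le X^{1/3+\eta}$. Then $E(X;q)\ll X^{1-\eta+\eps}/q$ for all square-free $q\le D$ apart from $O(\eta D)$ exceptions. The constant in the number of exceptions is absolute.
\end{corollary}

For the moduli that occur in sieve methods there are no exceptions. Recall that $\xi_q$ is \emph{well-factorable of level $D$} if, whenever $D=D_1D_2$ with $D_1,D_2\ge1$, it is the Dirichlet convolution of two $1$-bounded sequences supported on $[1,D_1]$ and $[1,D_2]$.

\begin{corollary}[Smooth and well-factorable moduli]\label{cor:wf}
Let $D=X^{1/3+\eta_0}$. Then $E(X;q)\ll X^{1-\eta_0+\eps}/q$ for every square-free $X^{1/1500}$-smooth $q\le D$. If $\xi_q$ is well-factorable of level $D$, then
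\begin{align*}
\sum_{q}\mu^2(q)|\xi_q|\,E(X;q)\ll X^{1-\eta_0+\eps}.
\end{align*}
\end{corollary}

\subsection{Proof sketch of Theorem \ref{thm:main}}
Suppose that $q\approx X^{1/3}$ and that $\lambda_1,\lambda_2$ are cuspidal. The progression has about $q^2$ terms, so the circle method applied to the variable $(n-r)/q$ uses fractions $a/c$ with $c\approx q$. Write $ab\equiv1\pmod c$. After Voronoi summation, the task is roughly to show that
\begin{align}\label{eq:sketch}
\sum_{c\asymp q}\ \sum_{0\le b<c}e_c\big(h\overline{qb}\big)F_1(c,b)\overline{F_2(c,b)}\ll q^{2-\delta},
\end{align}
where $F_1,F_2$ belong to the following class with $\ell=q$. We write $\Kl$ for the normalised Kloosterman sum.

\begin{definition}[Kloosterman polynomial]\label{def:F}
For square-free $\ell$ and $M\ge0$, let $\mathcal F(\ell,M)$ be the set of functions on $\Z^2$ of the form
\begin{align*}
F(c,b)=\frac{\1_{\gcd(c,\ell)=1}}{\sqrt\ell}\sum_{n\pmod\ell}A(n)\Kl(\rho n\overline c^2;\ell)\,e_\ell(\sigma nb\overline c),
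\end{align*}
where $\rho,\sigma$ are units modulo $\ell$ and $\frac1\ell\sum_{n\pmod \ell}|A(n)|^4\le M^4$.
\end{definition}

The $F_i$ have size about $1$ on average, so the trivial bound just fails to give \eqref{eq:sketch}. Their periodicity does not help, because each class $(c,b)$ modulo $q$ occurs $O(1)$ times. What we use instead is that $F_i$ takes $q^2$ values but depends on only $q$ coefficients.

If $q=q_1s$, this redundancy can be seen on very small sets. A class modulo $q_1$ contains about $s^2$ points $z=(c,b)$. On it, $F_i(z)$ is the inner product of a fixed unknown vector in $\C^s$ with an explicit vector. The class therefore contributes a bilinear form with an explicit $s\times s$ matrix
\begin{align*}
\mathbf M=\sum_z e_c\big(h\overline{qb}\big)\,v_zv_z'^{\,*},\qquad |v_z|,|v'_z|\approx\sqrt s .
\end{align*}
Its Hilbert--Schmidt norm is about $s^2$, which gives back the trivial bound. If the phases $e_c(h\overline{qb})$ were independent, then the trace of $(\mathbf M\mathbf M^*)^2$ would show that the operator norm is at most about $s^{7/4}$.

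It thus suffices to show that the phases at any four points of the class are uncorrelated as the class varies. This leads to exponential sums of length $q$ to a modulus of size $q^4$. We use Jutila's circle method to restrict $c$ to products of five primes of the same size, and the $q$-van der Corput method then saves a fixed power of $X$. The number of quadruples is only a power of $s$, so this is enough when $s$ is small.

\subsection{Comparison to the literature}
In \cite{GM2}, Grimmelt and Merikoski improved the dependence on $\theta$ in their method. For bounded $h$ it may well be possible to obtain part (i) from that work. The factor $X^{1/2}q^{1/2}$ in \eqref{eq:GM} is unchanged there, so it does not reach part (ii).

For the divisor function itself, the analogous barrier is the exponent $2/3$ of Selberg and Hooley. It has been passed for factorable moduli by Fouvry and Iwaniec \cite{FI} and Irving \cite{Irv}, among others, and for almost all moduli in \cite{GM3}. The form of Corollary \ref{cor:almostall} is modelled on \cite[Theorem 1.1]{GM3}. Those works improve on the Weil bound for individual Kloosterman sums. Here the bound to be improved already contains the cancellation in sums of Kloosterman sums that the Selberg conjecture would give.

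Several tools are taken from elsewhere. The circle method with overlapping arcs is due to Jutila \cite{Jut}, and the idea of using it with factorable moduli to Munshi \cite{Mun}. Its $L^2$ error term interacts badly with the major arcs of the divisor function. Blomer and Li \cite{BL} dealt with this by adding a second circle method, and we similarly remove the major arcs first. The $q$-van der Corput method goes back to Heath-Brown \cite{HB1} and Graham and Ringrose \cite{GR}, and Proposition \ref{prop:fractions} is close to \cite[Theorem 2]{HB2}. Bounding an operator norm by the trace of a power is standard; see Blomer and Pascadi \cite{BP} for a recent use with Kloosterman sums. The new step is the reduction to small matrices in Section \ref{sec:core}.

\subsection{Further developments}
The value of $\eta_0$ is very small. It has not been optimised, but the method will not come near the exponent $1/2$ that is needed for the triple correlation $d(n-1)d(n)d(n+1)$. The small factor is essential to the argument, and we prove nothing for prime $q>X^{1/3}$. We expect that the restrictions to square-free $q$ and to level one are only technical.

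\subsection{Notations and structure of the paper}
We write $e(x)=e^{2\pi ix}$ and $e_k(x)=e(x/k)$. A bar denotes the inverse to the relevant modulus, and a star restricts a sum to reduced classes. The sum
\begin{align*}
\Kl(n;k):=\frac1{\sqrt k}\sumstar_{u\pmod k}e_k(nu+\overline u)
\end{align*}
is real. It satisfies $|\Kl(n;k)|\le d(k)$ for square-free $k$ by the Weil bound, and for coprime $k_1,k_2$ we have
\begin{align}\label{eq:twist}
\Kl(n;k_1k_2)=\Kl(n\overline{k_2}^2;k_1)\Kl(n\overline{k_1}^2;k_2).
\end{align}
By Deligne's bound \cite{Del} we have $|\lambda_i(n)|\le d(n)$.

The notation $U\lsim W$ means that $U\ll_\eps X^\eps W$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O(X^{-100})$. Constants may depend on $\eta,\lambda_1,\lambda_2$, and $X$ is large. Throughout, $q\le X^{1/3+\eta}$ is square-free and
\begin{align}\label{eq:params}
\Delta:=X^\eta,\qquad Y:=X/q,\qquad C:=Y^{1/2},\qquad\text{so that}\quad q\le\Delta^{3/2}C .
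\end{align}

In Section \ref{sec:voronoi} we transform exponential sums over a progression into Kloosterman polynomials, and in Section \ref{sec:L4} we bound the fourth moment of the latter. Section \ref{sec:fractions} treats the four-point correlations. These are combined in Section \ref{sec:core} to give the main technical result, Theorem \ref{thm:core}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and the corollaries in Section \ref{sec:cor}.

\section{Voronoi summation in a progression}\label{sec:voronoi}
Let $\lambda\in\{\lambda_1,\lambda_2\}$. We use the Voronoi formula in the following form (see \cite[Chapter 4]{IK}). For $\gcd(u,k)=1$ and $g\in C_c^\infty(0,\infty)$,
\begin{align}\label{eq:voronoi}
\begin{split}
\sum_n\lambda(n)e_k(un)g(n)={}&\frac{\1_{\lambda=d}}{k}\int g(x)\Big(\log\frac x{k^2}+2\gamma\Big)\d x\\
&+\frac1k\sum_\pm\sum_{n\ge1}\lambda(n)e_k(\pm\overline un)\int g(x)\mathcal J_\pm\Big(\frac{\sqrt{nx}}k\Big)\d x .
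\end{split}
\end{align}
For $\lambda=d$ the kernels are $\mathcal J_-(y)=-2\pi Y_0(4\pi y)$ and $\mathcal J_+(y)=4K_0(4\pi y)$. For a cusp form of weight $\kappa$ they are $\mathcal J_-(y)=2\pi i^\kappa J_{\kappa-1}(4\pi y)$ and $\mathcal J_+=0$. By the standard asymptotics of Bessel functions, each kernel can be written as
\begin{align}\label{eq:bessel}
e(2y)U_1(y)+e(-2y)U_2(y),\qquad y^jU_i^{(j)}(y)\ll_{j,\eps}\min\{y^{-\eps},y^{-1/2}\}.
\end{align}
Suppose that $g$ is supported on $[X/4,4X]$ with $g^{(j)}\ll_j(B/X)^j$, where $1\le B,k\le X^{2}$. Integration by parts then shows that, up to a negligible error, the sum over $n$ may be restricted to
\begin{align}\label{eq:trunc}
n\le X^{\eps}k^2B^2/X .
\end{align}

\subsection{The transformation}
For the rest of this section let $\gcd(r,q)=1$. Let $g$ be supported on $[X/4,4X]$ with $|g|\le1$ and $g^{(j)}\ll_j(\Delta/X)^j$. Define
\begin{align}\label{eq:Sdef}
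S(\alpha):=\sum_{n\equiv r\pmod q}\lambda(n)g(n)e\Big(\alpha\frac{n-r}q\Big),\qquad g_\beta(x):=g(x)e\Big(\beta\frac{x-r}q\Big).
\end{align}
Note that \eqref{eq:trunc} applies to $g_\beta$ with any $B\gg\Delta+|\beta|Y$.

For $\gcd(a,c)=1$ we have
\begin{align*}
\1_{q|m}\,e_{qc}(am)=\frac1q\sum_{\substack{u\pmod{qc}\\u\equiv a\pmod c}}e_{qc}(um).
\end{align*}
We sort the terms by $f=\gcd(u,qc)$, which divides $q$ and is coprime to $c$. We always write
\begin{align*}
\ell=q/f,\qquad k=\ell c,\qquad \mathcal K_f(n;a):=\sumstar_{\substack{u\pmod k\\ fu\equiv a\pmod c}}e_k(-ru+n\overline u).
\end{align*}
Then \eqref{eq:voronoi} gives $S(a/c+\beta)=T(a,c,\beta)+R(a,c,\beta)$, where
\begin{align}
T(a,c,\beta)&:=\1_{\lambda=d}\sum_{\substack{f|q\\\gcd(f,c)=1}}\frac{\mathcal K_f(0;a)}{qk}\int g_\beta(x)\Big(\log\frac x{k^2}+2\gamma\Big)\d x,\nonumber\\
R(a,c,\beta)&:=\sum_{\substack{f|q\\\gcd(f,c)=1}}\frac1{qk}\sum_\pm\sum_{n\ge1}\lambda(n)\mathcal K_f(\pm n;a)\int g_\beta(x)\mathcal J_\pm\Big(\frac{\sqrt{nx}}k\Big)\d x.\label{eq:Rdef}
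\end{align}

\begin{lemma}\label{le:K}
Let $f|q$ and $\gcd(f,c)=1$.
\begin{enumerate}
\item If $\gcd(c,q)=1$ and $ab\equiv1\pmod c$, then
\begin{align*}
\mathcal K_f(n;a)=\sqrt\ell\,e_c(-ra\overline q)\Kl(-rn\overline c^2;\ell)\,e_\ell(-fnb\overline c)\,e\Big(\frac{fnb}{\ell c}\Big).
\end{align*}
\item If $\gcd(c,q)>1$, then $\mathcal K_f(0;a)=0$.
\item For all integers $m,n$,
\begin{align*}
\bigg|\sumstar_{a\pmod c}\mathcal K_f(m;a)\overline{\mathcal K_f(n;a)}\bigg|\le d(\ell)^2\,\ell\gcd(m-n,c).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the Chinese remainder theorem the sum equals $\sqrt\ell\Kl(-rn\overline c^2;\ell)\,e_c(-ra\overline q+fnb\overline\ell)$. Now use $\overline\ell/c\equiv-\overline c/\ell+1/(\ell c)\pmod 1$.

(2) Let $p|\gcd(c,q)$, so that $p|\ell$ and $p^2|k$. The substitution $u\mapsto u+k/p$ preserves the range of summation and multiplies the sum by $e_p(-r)\ne1$.

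(3) The sum over $a$ equals
\begin{align*}
\sumstar_{\substack{u,u'\pmod k\\u\equiv u'\pmod c}}e_k\big(r(u'-u)+m\overline u-n\overline{u'}\big).
\end{align*}
This factors over $p^\nu\|k$, with $(r,m,n)$ multiplied by a unit in each factor. If $p\nmid\ell$, the factor is a Ramanujan sum and is bounded by $\gcd(m-n,p^\nu)$. If $p\nmid c$, it is a product of two Kloosterman sums modulo $p$ and is bounded by $4p$.

In the remaining case $\nu\ge2$ and $p^{\nu-1}\|c$. Writing $u'=u(1+tp^{\nu-1})$, the factor becomes
\begin{align*}
\sumstar_{u\pmod{p^\nu}}e_{p^\nu}((m-n)\overline u)\sum_{t\pmod p}e_p\big(t(ru+n\overline u)\big).
\end{align*}
The inner sum confines $u$ to at most two classes modulo $p$. The sum over such a class vanishes unless $p^{\nu-1}|m-n$. So the factor is bounded by $2p\gcd(m-n,p^{\nu-1})$.
\end{proof}

Since $\sqrt\ell\Kl(0;\ell)=\mu(\ell)$, parts (1) and (2) give
\begin{align}\label{eq:T}
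T(a,c,\beta)=\1_{\lambda=d}\,\1_{\gcd(c,q)=1}\,e_c(-ra\overline q)\frac{\varphi(q)}{q^2c}\int g_\beta(x)L_c(x)\d x\lsim\frac Yc .
\end{align}

\subsection{Small denominators}
\begin{proposition}\label{prop:major}
For $c\le C/\Delta$ we have
\begin{align*}
\sumstar_{a\pmod c}\int_{|\beta|\le1/(cC)}|R(a,c,\beta)|^2\d\beta\lsim C+q .
\end{align*}
\end{proposition}

\begin{proof}
It suffices to treat one $f$ and one sign in \eqref{eq:Rdef}. By \eqref{eq:trunc} with $B=C/c$, we may restrict to $n\le N:=X^\eps\ell^2/q$. After this truncation we extend the integral to $\beta\in\R$ and apply Plancherel's theorem. Let $W$ be a fixed smooth majorant of $\1_{[1/4,4]}$ with compact support in $(0,\infty)$. We obtain the bound
\begin{align*}
\frac1{qk^2}\sumstar_{a\pmod c}\int W\Big(\frac xX\Big)\bigg|\sum_{n\le N}\lambda(n)\mathcal K_f(\pm n;a)\mathcal J_\pm\Big(\frac{\sqrt{nx}}k\Big)\bigg|^2\d x .
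\end{align*}
Expand the square as a sum over $m,n$. By \eqref{eq:bessel} the integral over $x$ is $\ll kX^{1/2}(mn)^{-1/4}$. It is negligible unless $|\sqrt m-\sqrt n|\le kX^{\eps-1/2}$, which implies $|m-n|\ll X^{2\eps}cq/C$. We now use Lemma \ref{le:K}(3) together with
\begin{align*}
(mn)^{-1/4}\le m^{-1/2}+n^{-1/2},\qquad\sum_{|j|\le J}\gcd(j,c)\le c+2d(c)J .
\end{align*}
The total is
\begin{align*}
\ll X^{O(\eps)}\frac{1}{qk^2}\cdot kX^{1/2}\cdot\ell\cdot N^{1/2}c\Big(1+\frac qC\Big)\ll X^{O(\eps)}\frac\ell q\,(C+q),
\end{align*}
as required.
\end{proof}

\subsection{Large denominators}
\begin{definition}[Elementary weight]
An \emph{elementary weight} is a function of the form
\begin{align*}
\psi(c,b)=\xi_c\,e(\vartheta_cb)\,(b/c)^\nu,\qquad 0\le b<c,
\end{align*}
where $|\xi_c|\le1$, $\vartheta_c\in\R$ and $\nu\in\Z_{\ge0}$.
\end{definition}
Products and complex conjugates of elementary weights are elementary.

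\begin{proposition}\label{prop:structure}
Let $C\le Q\le X$, $\Delta\le B\le X$ and $|\beta|\le B/Y$. For each $f|q$ there are a positive measure $\mu_f$ of total mass $\lsim f^{-1/4}QB^2$, elementary weights $\psi_\tau$, and functions $F_\tau\in\mathcal F(q/f,1)$ such that, up to a negligible error,
\begin{align*}
R(a,c,\beta)=e_c(-ra\overline q)\sum_{f|q}\int\psi_\tau(c,b)F_\tau(c,b)\d\mu_f(\tau).
\end{align*}
This holds for all $c\in[Q,32Q]$ coprime to $q$ and all $0\le b<c$ with $ab\equiv1\pmod c$.
\end{proposition}

\begin{proof}
Fix $f$ and a sign in \eqref{eq:Rdef}, and put $\Lambda:=Q^2B^2/Y\ge1$. By \eqref{eq:trunc} we may restrict to $n\le N:=X^\eps\Lambda\ell/f$. Insert Lemma \ref{le:K}(1) and substitute $x=c^2y$. Apart from the factor $e_c(-ra\overline q)$, we get
\begin{align*}
\int\frac cq\,g_\beta(c^2y)\frac1{\sqrt\ell}\sum_{n\le N}\lambda(n)\mathcal J_\pm\Big(\frac{\sqrt{ny}}\ell\Big)\Kl(\mp rn\overline c^2;\ell)\,e_\ell(\mp fnb\overline c)\,e\Big(\pm\frac{fnb}{\ell c}\Big)\d y .
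\end{align*}
Here $y\asymp X/Q^2$. The factor $cg_\beta(c^2y)/(32Q)$ will be our $\xi_c$. The remaining factor $32Q/q$ and the integration over $y$ contribute $O(Y/Q)$ to the mass.

Split $[1,N]$ into blocks of at most $\lceil\ell/f\rceil\le\ell$ consecutive integers. In a block write $n=n_0+m$ with $0\le m<\ell/f$. Then
\begin{align*}
e\Big(\pm\frac{fnb}{\ell c}\Big)=e\Big(\pm\frac{fn_0}{\ell c}\,b\Big)\sum_{\nu\ge0}\frac{(\pm2\pi i)^\nu}{\nu!}\Big(\frac{fm}\ell\Big)^\nu\Big(\frac bc\Big)^\nu .
\end{align*}
For each $y$, each block and each $\nu$, we obtain an elementary weight times a Kloosterman polynomial. Its coefficients are $\lambda(n)\mathcal J_\pm(\sqrt{ny}/\ell)(fm/\ell)^\nu\lsim1$ on the block and zero elsewhere.

If $\ell\ge f$, there are $O(X^\eps\Lambda)$ blocks, and each polynomial lies in $\mathcal F(\ell,M)$ with $M\lsim f^{-1/4}$. If $\ell<f$, there are at most $X^\eps\Lambda\ell/f$ blocks, each with $M\lsim\ell^{-1/4}$. In both cases the values of $M$ sum to $\ll X^{O(\eps)}\Lambda f^{-1/4}$. After normalising to $M=1$, the total mass is $\ll X^{O(\eps)}(Y/Q)\Lambda f^{-1/4}=X^{O(\eps)}f^{-1/4}QB^2$.
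\end{proof}

\section{A mean value theorem for Kloosterman polynomials}\label{sec:L4}
\begin{proposition}\label{prop:L4}
For $F\in\mathcal F(\ell,M)$ we have
\begin{align*}
\sum_{c,b\pmod\ell}|F(c,b)|^4\ll_\eps\ell^{2+\eps}M^4 .
\end{align*}
\end{proposition}

This follows from a large sieve inequality for products of two Kloosterman sums.

\begin{lemma}\label{le:sieve}
Let $p$ be a prime and $j\in\Z$. The matrix with entries
\begin{align*}
\Kl(xn;p)\Kl(x(n+j);p),\qquad x\in\mathbb F_p^\times,\quad n\in\mathbb F_p,
\end{align*}
has operator norm $\ll(p\gcd(j,p))^{1/2}$.
\end{lemma}

\begin{proof}
The entries are bounded by $4$. We may therefore assume that $p\nmid 2j$, and we may discard the columns $n=0$ and $n=-j$. Put $m=n+j$. Opening both sums, with variables $u$ and $ut$, we have
\begin{align*}
\Kl(xn;p)\Kl(xm;p)&=\frac1p\sum_{t,u\ne0}e_p\big(xu(n+mt)+\overline u(1+\overline t)\big)\\
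&=\frac1{\sqrt p}\sum_{t\ne0,-1}\Kl\big(x(n+mt)(1+\overline t);p\big)-\frac1p .
\end{align*}
Let $\chi$ be the quadratic character. The equation $(n+mt)(1+\overline t)=y$ is quadratic in $t$, with discriminant $(y-j)^2-4ny$. Its number of solutions $t\ne0,-1$ is $1+\chi((y-j)^2-4ny)$ if $y\ne0$, and is $1$ if $y=0$. Since $\sum_{y\in\mathbb F_p}\Kl(xy;p)=0$, it follows that
\begin{align*}
\Kl(xn;p)\Kl(xm;p)=\frac1{\sqrt p}\sum_{y\ne0}\Kl(xy;p)\,\chi(y)\,\chi\big((y-j)^2\overline{4y}-n\big)-\frac1p .
\end{align*}
The matrix $\Kl(xy;p)=p^{-1/2}\sum_{u\ne0}e_p(xu)e_p(y\overline u)$ has norm at most $\sqrt p$. The circulant matrix $\chi(v-n)$ has norm $\sqrt p$, and the map $y\mapsto(y-j)^2\overline{4y}$ is at most two-to-one. So the right-hand side defines a matrix of norm at most $\sqrt{2p}+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:L4}]
By Parseval's identity in $b$, applied to $|F|^2$, the sum equals
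\begin{align*}
\frac1\ell\sum_{j\pmod\ell}\ \sumstar_{c\pmod\ell}\bigg|\sum_{n\pmod\ell}A(n+j)\overline{A(n)}\Kl(\rho n\overline c^2;\ell)\Kl(\rho(n+j)\overline c^2;\ell)\bigg|^2 .
\end{align*}
By \eqref{eq:twist}, the matrix in $(c,n)$ is a tensor product over $p|\ell$. Each factor consists of rows of the matrix in Lemma \ref{le:sieve}, each row occurring at most twice. Its squared norm is therefore $\ll\ell^{1+\eps}\gcd(j,\ell)$. The claim follows from $\sum_n|A(n+j)A(n)|^2\le\ell M^4$ and $\sum_j\gcd(j,\ell)\le\ell d(\ell)$.
\end{proof}

\section{Correlations of Kloosterman fractions}\label{sec:fractions}
Let $h\ne0$, let $P$ be large, and put $Q=P^5$. Let $\mathcal C\subseteq[Q,32Q]$ be the set of products of five distinct primes in $(P,2P]$ that do not divide $hq$. For $c\in\mathcal C$ define
\begin{align*}
w(c,b):=\1_{\gcd(b,c)=1}\,e_c\big(h\overline{qb}\big).
\end{align*}

\begin{proposition}\label{prop:fractions}
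Let $c_1,\dots,c_4\in\mathcal C$, any two of which are equal or coprime. Let $t_1,\dots,t_4$ be integers such that each difference $t_i-t_j$ is zero or coprime to $c_1c_2c_3c_4$. Assume that
\begin{align}\label{eq:unpaired}
\{(c_1,t_1),(c_3,t_3)\}\ne\{(c_2,t_2),(c_4,t_4)\}\quad\text{as multisets}.
\end{align}
Let $\phi:\Z\to\C$ be $1$-bounded with period $s\le P^{1/2}$, let $\vartheta\in\R$, and let $I$ be an interval of length at most $32Q$. Then
\begin{align*}
\sum_{b\in I}\phi(b)e(\vartheta b)\,w(c_1,b+t_1)\overline{w(c_2,b+t_2)}\,w(c_3,b+t_3)\overline{w(c_4,b+t_4)}\ll_\eps Q^{1-1/40+\eps}.
\end{align*}
\end{proposition}

\begin{proof}
For $c\in\{c_1,\dots,c_4\}$ put
\begin{align*}
\mathcal R_c(x):=\sum_{i:\,c_i=c}\frac{(-1)^{i+1}}{x+t_i}.
\end{align*}
By the Chinese remainder theorem, the product of the four $w$ factors is $\prod_p\phi_p(b)$, taken over at most $20$ primes. For $p|c$ we have $\phi_p(b)=e_p(u_p\mathcal R_c(b))$ with a unit $u_p$, except on at most four classes where $\phi_p$ vanishes.

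Call $c$ \emph{active} if $\mathcal R_c\ne0$. In that case $\mathcal R_c$ has a pole modulo every $p|c$, because distinct $t_i$ remain distinct modulo $p$ and the residues are $\pm1$ or $\pm2$. By \eqref{eq:unpaired} some modulus is active. If two distinct moduli are active, let $m$ be a product of eight of their prime factors. Otherwise let $m$ be the active modulus. In the latter case there are at most two distinct moduli, since an inactive one occurs at least twice. In both cases $P^5\le m\ll P^8$, and at most twelve primes remain. We divide them into three groups of at most four, with products $k_1',k_2,k_3$, and set $k_1=sk_1'$.

Put $N=32Q$. Suppose that $u,v$ are $1$-bounded, that $u$ has period $k$, that $v$ is supported on an interval of length $N$, and that $2\le J\le N/k$. Averaging over the shifts $b\mapsto b+jk$ and applying Cauchy--Schwarz gives
\begin{align*}
\bigg|\frac1N\sum_bu(b)v(b)\bigg|^2\ll\frac1J+\max_{0<j<J}\bigg|\frac1N\sum_bv(b+jk)\overline{v(b)}\bigg| .
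\end{align*}
We apply this successively with $(k,J)=(k_1,\lfloor P^{1/2}\rfloor)$, $(k_2,\lfloor P\rfloor)$ and $(k_3,\lfloor P\rfloor)$. The $i$-th step removes the factors belonging to the $i$-th group. The first step also removes $\phi$ and turns $e(\vartheta b)$ into a constant. Let $N\sigma_i$ be the largest absolute value of a sum that occurs after $i$ steps. Then
\begin{align}\label{eq:sigmas}
\sigma_0^2\ll P^{-1/2}+\sigma_1,\qquad\sigma_1^2\ll P^{-1}+\sigma_2,\qquad\sigma_2^2\ll P^{-1}+\sigma_3 .
\end{align}

The final sums run over intervals and have modulus $m$. Their phase at $p|m$ is obtained from $u_p\mathcal R_c$ by taking three differences, with shifts $j_ik_i\not\equiv0\pmod p$. A non-empty proper subset of $\mathbb F_p$ is not invariant under any non-zero shift, so a pole survives each difference. The phase therefore has between $1$ and $32$ poles, all simple. By Weil's bound for rational functions (see \cite{Bom}), the complete sum modulo $p$ is $O(\sqrt p)$, also after twisting by any additive character. Completing the sum gives
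\begin{align*}
\sigma_3\ll\frac1N\Big(\frac Nm+\log m\Big)\sqrt m\ll P^{-1+\eps}.
\end{align*}
By \eqref{eq:sigmas} we get $\sigma_0\ll P^{-1/8+\eps}$, which is the claim.
\end{proof}

\section{Twisted averages of Kloosterman polynomials}\label{sec:core}
We keep the notation of Section \ref{sec:fractions} and assume that $Q\le X$. The following is the precise form of \eqref{eq:sketch}.

\begin{theorem}\label{thm:core}
Let $\ell,\ell'$ divide $q$, and let $F\in\mathcal F(\ell,1)$ and $F'\in\mathcal F(\ell',1)$. Let $s|\gcd(\ell,\ell')$, and let $H$ be a positive multiple of $s$ with
\begin{align*}
H\le P^{1/2},\qquad qH\le sQ .
\end{align*}
Let $\psi$ be an elementary weight. For each $c\in\mathcal C$ let $\mathcal I_c\subseteq[0,c)$ be a union of at most $J$ intervals. Then
\begin{align*}
\mathcal S:=\sum_{c\in\mathcal C}\sum_{b\in\mathcal I_c}\psi(c,b)w(c,b)F(c,b)\overline{F'(c,b)}\lsim Q^2\Big(\frac{s^{3/4}}H+\frac{sJ^{1/4}}{Q^{1/160}}\Big).
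\end{align*}
\end{theorem}

When $Q$ is close to $q$, the parameter $H$ is close to $s$, and the saving in the first term is $s^{-1/4}$.

\subsection{Reduction to small matrices}
Put $q_1=q/s$ and write $z=(c,b)$. Let $\omega(z)=\psi(z)w(z)$ on the range of summation, and $\omega(z)=0$ elsewhere on $\Z^2$. By \eqref{eq:twist} and the Chinese remainder theorem,
\begin{align*}
F(z)=\frac1{\sqrt s}\sum_{n\pmod s}F_n(z)v_z(n),\qquad v_z(n):=\1_{\gcd(c,s)=1}\Kl(\rho_1n\overline c^2;s)\,e_s(\sigma_1nb\overline c).
\end{align*}
Here $\rho_1,\sigma_1$ are units modulo $s$, and $F_n\in\mathcal F(\ell/s,M_n)$ with $\frac1s\sum_nM_n^4\le1$. We regard $v_z$ and $\mathbf F(z):=s^{-1/2}(F_n(z))_n$ as column vectors in $\C^s$. Define $v'_z$ and $\mathbf F'(z)$ in the same way from $F'$. Then
\begin{align*}
F(z)\overline{F'(z)}=\mathbf F(z)^{\mathsf T}\,v_zv_z'^{\,*}\,\overline{\mathbf F'(z)},\qquad |v_z|^2,|v'_z|^2\lsim s .
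\end{align*}
The vectors $\mathbf F(z)$ and $\mathbf F'(z)$ depend only on $z$ modulo $q_1$. Averaging over shifts of $z$ by $\mathcal U:=q_1\{1,\dots,H\}^2$, we get
\begin{align*}
\mathcal S=\frac1{H^2}\sum_{z\in\mathcal B}\mathbf F(z)^{\mathsf T}\,\mathbf M(z)\,\overline{\mathbf F'(z)},\qquad\mathbf M(z):=\sum_{u\in\mathcal U}\omega(z+u)\,v_{z+u}v_{z+u}'^{\,*}.
\end{align*}
Since $q_1H\le Q$, we may take $\mathcal B=\Z^2\cap[-Q,32Q]^2$.

We have $|\mathbf F|^4\le\frac1s\sum_n|F_n|^4$ and $\ell/s\le Q$. Proposition \ref{prop:L4} therefore gives $\sum_{z\in\mathcal B}|\mathbf F(z)|^4\lsim Q^2$, and likewise for $\mathbf F'$. By H\"older's inequality,
\begin{align}\label{eq:holder}
\mathcal S\lsim\frac{Q^{3/2}}{H^2}\bigg(\sum_{z\in\mathcal B}\|\mathbf M(z)\|_{\mathrm{op}}^4\bigg)^{1/4}.
\end{align}
The coefficients of $F$ and $F'$ no longer appear.

\subsection{The fourth moment of the operator norm}
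Write $\omega_i,v_i,v_i'$ for the values at $z+u_i$. Then
\begin{align}\label{eq:trace}
\|\mathbf M\|_{\mathrm{op}}^4\le\operatorname{tr}\big((\mathbf M\mathbf M^*)^2\big)=\sum_{u_1,\dots,u_4\in\mathcal U}\omega_1\overline{\omega_2}\,\omega_3\overline{\omega_4}\,(v_1'^{\,*}v_2')(v_2^*v_3)(v_3'^{\,*}v_4')(v_4^*v_1).
\end{align}

Consider first the terms with $\{u_1,u_3\}=\{u_2,u_4\}$ as multisets. Those with $u_1=u_2$ and $u_3=u_4$ contribute $\lsim s^2\sum_{u_1,u_3}|v_1^*v_3|^2$. Fix $u_1$ and the first coordinate of $u_3$. Since $\gcd(q_1,s)=1$, the second coordinate of $z+u_3$ runs $H/s$ times through the classes modulo $s$. By Parseval's identity the sum over this coordinate is $\lsim H|v_1|^2\lsim Hs$. So these terms contribute $\lsim H^4s^3$ for each $z$. The terms with $u_1=u_4$ and $u_2=u_3$ are bounded in the same way, with $v$ and $v'$ interchanged.

For every other quadruple, write $z+u_i=(c_i,b+t_i)$. We fix $c$ and sum over $b$, and we may assume that all $c_i$ lie in $\mathcal C$. Each of the differences $c_i-c_j$ and $t_i-t_j$ is $q_1$ times an integer of absolute value less than $P$. So it is either zero or coprime to every element of $\mathcal C$. Hence the $c_i$ and $t_i$ satisfy the hypotheses of Proposition \ref{prop:fractions}.

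The product of the four inner products in \eqref{eq:trace} is $\lsim s^4$ and has period $s$ in $b$. The conditions $b+t_i\in\mathcal I_{c_i}$ define a union of $O(J)$ intervals. On each of them, the product of the four $\psi$ factors is a bounded constant times $e(\vartheta b)$ times a monotone function with values in $[0,1]$. By partial summation and Proposition \ref{prop:fractions}, the sum over $b$ is $\lsim s^4JQ^{1-1/40}$.

There are $O(Q)$ values of $c$ and at most $H^8$ quadruples. Altogether,
\begin{align*}
\sum_{z\in\mathcal B}\|\mathbf M(z)\|_{\mathrm{op}}^4\lsim Q^2\big(H^4s^3+H^8s^4JQ^{-1/40}\big).
\end{align*}
Inserting this into \eqref{eq:holder} proves Theorem \ref{thm:core}.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Fix $h$ and $r$. Recall \eqref{eq:params}; we have to show that the error is $\lsim Y/\Delta$. Set
\begin{align*}
V:=\Delta^4,\qquad Z:=\Delta^{21},\qquad Q=P^5:=ZC .
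\end{align*}
Then $X^{1/3}\le Q\le X$.

Choose a smooth $g_1:\R\to[0,1]$ supported on $[X,2X]$, equal to $1$ on $[X+X/\Delta,2X-X/\Delta]$, with $g_1^{(j)}\ll_j(\Delta/X)^j$. Choose a smooth $g_2:\R\to[0,1]$ supported on $[X/4,4X]$, equal to $1$ on $[X/2,5X/2]$, with $g_2^{(j)}\ll_jX^{-j}$. Put $r_1=r$ and $r_2=r+h$. Let $S_i=T_i+R_i$ be as in Section \ref{sec:voronoi}, for the data $(\lambda_i,r_i,g_i)$.

Replacing the sharp cut-off by $g_1$ costs $\lsim Y/\Delta$, both in the sum and in \eqref{eq:MT}. By orthogonality,
\begin{align}\label{eq:circle}
\sum_{n\equiv r\pmod q}g_1(n)\lambda_1(n)\lambda_2(n+h)=\int_{\R/\Z}S_1\overline{S_2},\qquad\int_{\R/\Z}|S_i|^2\lsim Y .
\end{align}
Let $\mathfrak M\subseteq\R/\Z$ be the union of the disjoint arcs
\begin{align*}
\Big|\alpha-\frac ac\Big|\le\frac1{cC},\qquad c\le C/V,\quad\gcd(a,c)=1,
\end{align*}
and let $\mathfrak m$ be its complement.

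\subsection{Major arcs}
By Proposition \ref{prop:major} we have $\int_{\mathfrak M}|R_i|^2\lsim C(C+q)/V\ll Y/\Delta^2$. By Cauchy--Schwarz and \eqref{eq:circle}, we may replace $S_1\overline{S_2}$ by $T_1\overline{T_2}$ on $\mathfrak M$ with an error $\lsim Y/\Delta$.

This product vanishes unless $\lambda_1=\lambda_2=d$. In that case we insert \eqref{eq:T}. The integrals in \eqref{eq:T} decay rapidly for $|\beta|>\Delta/Y$, while $1/(cC)\ge V/Y$. So we may extend the integration to $\beta\in\R$, and Parseval's identity gives, up to a negligible error,
\begin{align*}
\int_{\mathfrak M}T_1\overline{T_2}=\frac{\varphi(q)^2}{q^3}\sum_{\substack{c\le C/V\\\gcd(c,q)=1}}\frac{\mathfrak r_c(h)}{c^2}\int g_1(x)L_c(x)L_c(x+h)\d x .
\end{align*}
Since $|\mathfrak r_c(h)|\le\gcd(h,c)$, completing the sum over $c$ costs $\lsim YV/C\le Y/\Delta$. This produces the main term, and it remains to show that $\int_{\mathfrak m}S_1\overline{S_2}\lsim Y/\Delta$.

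\subsection{A fourth moment on the minor arcs}
\begin{lemma}\label{le:minor}
We have $\int_{\mathfrak m}|S_i|^4\lsim\Delta^{39}Y^2$.
\end{lemma}

\begin{proof}
Let $\alpha\in\mathfrak m$. By Dirichlet's theorem there is a reduced fraction $a_0/c_0$ with $c_0\le C$ and $|c_0\alpha-a_0|\le1/C$. Since $\alpha\notin\mathfrak M$, we have $c_0>C/V$.

In the solutions of $ac_0-a_0c=1$, the number $c$ runs through a reduced class modulo $c_0$. By inclusion-exclusion, among any $K$ consecutive members of this class at least $K\varphi(q)/q-d(q)$ are coprime to $q$. So there is a solution with $\gcd(c,q)=1$ and $C\le c\lsim C$. It satisfies
\begin{align*}
\Big|\alpha-\frac ac\Big|\le\frac1{c_0C}+\frac1{c_0c}\le\frac{2V}Y .
\end{align*}
Split the range of $c$ dyadically and apply Proposition \ref{prop:structure} with $B=2V$. By Minkowski's inequality, Proposition \ref{prop:L4} and \eqref{eq:T}, for each $|\beta|\le2V/Y$ we have
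\begin{align*}
\sum_c\sumstar_{a\pmod c}|S_i(a/c+\beta)|^4\lsim(CV^2)^4(C+q)^2 .
\end{align*}
Integrating over $\beta$ gives $\lsim V^9Y(C+q)^2\ll\Delta^{39}Y^2$.
\end{proof}

\subsection{Passing to factorable denominators}
Let $\mathcal C$ be as in Section \ref{sec:fractions}. Only $O(1)$ primes in $(P,2P]$ divide $hq$, so
\begin{align*}
\Phi:=\sum_{c\in\mathcal C}\varphi(c)\gg Q^2(\log X)^{-5}.
\end{align*}
Following Jutila \cite{Jut}, define on $\R/\Z$
\begin{align*}
I(\alpha):=\frac Y{2\Phi}\sum_{c\in\mathcal C}\ \sumstar_{a\pmod c}\1_{\|\alpha-a/c\|\le1/Y}.
\end{align*}
The fractions are $(32Q)^{-2}$-spaced, so $I\lsim1$. The mean value of $I$ is $1$. For $n\ne0$ its $n$-th Fourier coefficient is
\begin{align*}
\ll\frac1\Phi\min\Big\{1,\frac Y{|n|}\Big\}\sum_{c\le32Q}\gcd(n,c)\lsim\frac{d(|n|)}Q\min\Big\{1,\frac Y{|n|}\Big\}.
\end{align*}
Hence $\|1-I\|_2\lsim C/Q=1/Z$. By H\"older's inequality and Lemma \ref{le:minor},
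\begin{align*}
\int_{\mathfrak m}(1-I)S_1\overline{S_2}\lsim\Delta^{39/2}Y/Z\le Y/\Delta .
\end{align*}

On the arcs that define $I$ we have $T_i\lsim Y^{1/2}/Z$ by \eqref{eq:T}. By \eqref{eq:circle} and $I\lsim1$, replacing $S_i$ by $R_i$ on each of these arcs costs $\lsim Y/Z$. It therefore suffices to prove that, for each $|\beta|\le1/Y$,
\begin{align}\label{eq:goal}
\mathcal E(\beta):=\frac1\Phi\sum_{c\in\mathcal C}\ \sumstar_{\substack{a\pmod c\\a/c+\beta\in\mathfrak m}}R_1(a,c,\beta)\overline{R_2(a,c,\beta)}\lsim\frac Y\Delta .
\end{align}

The minor arc condition takes a simple form in terms of the inverse of $a$.

\begin{lemma}\label{le:intervals}
Let $c\in\mathcal C$ and $|\beta|\le1/Y$. There is a union $\mathcal I_c\subseteq[0,c)$ of $O(Z^2)$ intervals with the following property. If $0\le b<c$ and $ab\equiv1\pmod c$, then $a/c+\beta\in\mathfrak m$ if and only if $b\in\mathcal I_c$.
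\end{lemma}

\begin{proof}
We have $\alpha\in\mathfrak M$ if and only if $|c_0\alpha-a_0|\le1/C$ for some integers $a_0$ and $1\le c_0\le C/V$. Coprimality need not be imposed, since a common factor can be divided out. Take $\alpha=a/c+\beta$ and $j=ac_0-a_0c$. The condition becomes the existence of integers $j,c_0$ with
\begin{align*}
c_0\equiv jb\pmod c,\qquad1\le c_0\le C/V,\qquad|j/c+c_0\beta|\le1/C .
\end{align*}
These force $0<|j|\le64Z$. For each $j$, the last two conditions confine $c_0$ to a subinterval of $(0,c)$ that does not depend on $b$. The first condition then says that $b$ lies in a union of at most $|j|+1$ intervals. We let $\mathcal I_c$ be the complement of the union of these sets over $j$.
\end{proof}

\subsection{Conclusion}
Apply Proposition \ref{prop:structure} with $B=\Delta$ to both $R_1$ and $R_2$. The phases in front combine to
\begin{align*}
e_c(-r_1a\overline q)\,\overline{e_c(-r_2a\overline q)}=e_c(ha\overline q)=w(c,b).
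\end{align*}
We have $(Q\Delta^2)^2=\Delta^{46}Y$. Together with Lemma \ref{le:intervals} this gives
\begin{align}\label{eq:last}
\mathcal E(\beta)\lsim\Delta^{46}Y\max_{f,f'|q}\frac{\sup|\mathcal S|}{(ff')^{1/4}Q^2}+1 .
\end{align}
Here $\mathcal S$ runs over sums as in Theorem \ref{thm:core}, with $\ell=q/f$, $\ell'=q/f'$ and $J\ll Z^2$. For any $s\le X^{1/600}$, the second term in Theorem \ref{thm:core} satisfies
\begin{align*}
sJ^{1/4}Q^{-1/160}\ll X^{1/600-1/480}\Delta^{11}\le\Delta^{-50},
\end{align*}
because $\eta\le\eta_0$. Note also that $P^{1/2}\ge X^{1/30}$, so the choices of $H$ below satisfy $H\le P^{1/2}$.

In case (i) we take $s=1$ and $H=\lceil\Delta^{50}\rceil$. Here $q\le\Delta^{-30}C$, so $qH\le Q$. The first term in Theorem \ref{thm:core} is at most $\Delta^{-50}$.

In case (ii) let $s_0\in[\Delta^{200},X^{1/600}]$ be a divisor of $q$, and take $H=s=s_0/\gcd(s_0,ff')$. Since $q$ is square-free, $s$ divides both $\ell$ and $\ell'$. We also have $q\le\Delta^{3/2}C\le Q$. The first term in Theorem \ref{thm:core} is $s^{-1/4}$, and
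\begin{align*}
(ff')^{-1/4}s^{-1/4}\le s_0^{-1/4}\le\Delta^{-50}.
\end{align*}

In both cases \eqref{eq:last} gives $\mathcal E(\beta)\lsim Y/\Delta^4$. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:main}.\qed

\section{Proof of Corollaries \ref{cor:almostall} and \ref{cor:wf}}\label{sec:cor}
\begin{proof}[Proof of Corollary \ref{cor:almostall}]
By Theorem \ref{thm:main}(i) we may assume that $D>X^{1/4}$. By part (ii), an exceptional modulus has no prime factor in $[X^{200\eta},X^{1/600}]$. An upper bound sieve and Mertens' theorem show that the number of such $q\le D$ is
\begin{align*}
\ll D\prod_{X^{200\eta}\le p\le X^{1/600}}\Big(1-\frac1p\Big)\ll\eta D,
\end{align*}
as claimed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wf}]
Take $\eta=\eta_0$, so that $X^{200\eta}=X^{1/1000}$. By Theorem \ref{thm:main}(i) we need only consider $q>X^{1/3-20\eta}$.

If $q$ is $X^{1/1500}$-smooth, multiply its prime factors together one at a time until the product first reaches $X^{1/1000}$. This product is at most $X^{1/600}$, so part (ii) applies.

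If $\xi_q\ne0$, then $q=q_1s$ with $s\le X^{1/600}$ and $q_1\le DX^{-1/600}$. It follows that $s\ge X^{1/600-21\eta}\ge X^{200\eta}$, so part (ii) applies again. Since $|\xi_q|\le1$, summing over $q$ completes the proof.
\end{proof}

\end{document}
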